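\documentclass[10pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\title{PAC fields from the pigeonhole principle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\DeclareMathOperator{\dcl}{dcl}
\DeclareMathOperator{\gal}{Gal}
\DeclareMathOperator{\sym}{Sym}
\DeclareMathOperator{\sur}{sur}
\DeclareMathOperator{\fix}{fix}
\DeclareMathOperator{\outd}{out}
\DeclareMathOperator{\ind}{in}
\newcommand{\Aa}{\mathbb{A}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\Zz}{\mathbb{Z}}
\newcommand{\Rr}{\mathbb{R}}
\newcommand{\Ff}{\mathbb{F}}
\newcommand{\Ee}{\mathbb{E}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{innercustomthm}{Theorem}
\newenvironment{customthm}[1]
  {\renewcommand\theinnercustomthm{#1}\innercustomthm}
  {\endinnercustomthm}

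\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\begin{document}

\begin{abstract}
We study fields whose definable sets obey elementary rules of counting. We show that an infinite field with a non-trivial multiplicative measure invariant under definable bijections is perfect and pseudo algebraically closed (PAC), and that its absolute Galois group is procyclic. It follows that every infinite measurable field is pseudofinite. This answers a question of Macpherson and Steinhorn and proves the measurable case of Pillay's conjecture that supersimple fields are PAC. We also show that the theory of finite fields is axiomatized by the field axioms and a double counting scheme, and we determine the bounded fields in which injective definable self-maps are surjective.
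\end{abstract}

\maketitle

\section{Introduction}

This paper is about \emph{pseudo algebraically closed (PAC) fields}, that is, fields over which every absolutely irreducible variety has a rational point. Ax showed in \cite{Ax} that the infinite models of the theory of finite fields, called \emph{pseudofinite}, are the perfect PAC fields with absolute Galois group $\widehat{\Zz}$. Hrushovski \cite{Hr} carried the PAC property over to strongly minimal theories, and his work shows that perfect bounded PAC fields are supersimple. (A field is \emph{bounded} if it has finitely many separable extensions of each degree.) The stable case was developed by Pillay and Polkowska (\cite{PilPol}, \cite{Pol}). Hoffmann and Kowalski (\cite{HK1}, \cite{HK2}) described existentially closed actions of finite groups through the PAC property of their invariants, and obtained new simple theories in this way.

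In all these works, rational points are provided in advance, by Weil's theorem or by existential closedness, and tameness is deduced from them. The central open question goes in the opposite direction: Pillay conjectured that every infinite supersimple field is PAC. Such a field is perfect and bounded (\cite{PiPo}) and has trivial Brauer group (\cite{PSW}). Rational points have been found on elliptic and hyperelliptic curves with generic moduli (\cite{MPP}), and on elliptic curves when the field has a unique quadratic extension (\cite{MPW}).

To our knowledge, the conjecture has remained open even for the \emph{measurable} fields of Macpherson and Steinhorn (\cite{MS}, see also \cite{EM}). These are supersimple fields whose definable sets have a dimension and a measure with the formal properties established for pseudofinite fields by Chatzidakis, van den Dries and Macintyre in \cite{CDM}. Scanlon showed that an infinite measurable field has absolute Galois group $\widehat{\Zz}$ (see \cite{MS}), and Macpherson and Steinhorn asked whether it has to be pseudofinite. Earlier, Kraj\'{\i}\v{c}ek and Scanlon \cite{KS} had computed the same Galois group for fields with a strong ordered Euler characteristic, and had asked which fields carry one.

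We answer both questions, using much less than measurability. By a \emph{measure} on a field $K$, we mean a family of finitely additive probability measures on the definable subsets of the powers $K^d$, which is invariant under definable bijections and multiplicative on Cartesian products (Definition \ref{def:measure}). It is \emph{non-trivial} if it takes a value other than $0$ and $1$. We assume no simplicity, no definability of the measure and no Fubini property.

\begin{customthm}{\ref{thm:main}}
An infinite field with a non-trivial measure is perfect and PAC, and its absolute Galois group is procyclic.
\end{customthm}

Measures can be constructed from purely combinatorial hypotheses. We say that $K$ satisfies \emph{double counting} if there is no definable directed graph of finite valency on a power of $K$ in which every out-degree exceeds every in-degree.

\begin{customthm}{\ref{thm:dc}}
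A field satisfies double counting if and only if it is finite or pseudofinite.
\end{customthm}

In particular, infinite measurable fields are pseudofinite (Corollary \ref{cor:ms}). Ax observed that over an algebraic extension of a finite field, injective definable self-maps are surjective; this is the source of the Ax--Grothendieck theorem. Our third result is a converse.

\begin{customthm}{\ref{thm:php}}
For an infinite bounded field $K$, the following are equivalent.
\begin{enumerate}
\item Every definable injection of a definable set into itself is onto.
\item There are no $n,k\geqslant 1$ such that $k+1$ copies of $K^n$ embed definably into $k$ copies of $K^n$.
\item $K$ is perfect and PAC, and $\gal(K)$ is procyclic.
\item $K$ is elementarily equivalent to an ultraproduct of algebraic extensions of finite fields.
\end{enumerate}
\end{customthm}

The new implication is $(2)\Rightarrow(3)$. In the other direction, Halupczok \cite{Hal} extended the measure of \cite{CDM} to the fields in Item (3). We do not prove Pillay's conjecture in full, but Theorem \ref{thm:php} shows that any counterexample has a paradoxical decomposition definable in the language of rings.

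Here is the idea of the proof of Theorem \ref{thm:main}. The measure assigns a volume to each variety, and we study the volumes of quotients by finite groups. The symmetric powers of a curve $D$ give numbers $a_n(D)$, which play the role of $\#D(\Ff_{q^n})/q^n$. If $D$ has a rational point, then the Riemann--Roch theorem makes $\exp\sum_n(a_n(D)-1)T^n/n$ a polynomial. To an arbitrary curve $C$ we attach curves $D$ of bounded genus, with rational points, which parametrize isomorphisms between two fibres of a Galois cover. The Cauchy--Schwarz inequality shows that, in the limit, $a_n(D)\geqslant 1$ for all $n$, and that $a_1(D)>1$ unless $C$ has volume $1$. But the exponential of a non-zero series with non-negative coefficients is never a polynomial.

Several ingredients have earlier sources. Proposition \ref{prop:cyclic} adapts the count of irreducible polynomials from \cite{KS} and \cite{MS}. Lemma \ref{lem:zeta}(2) is the classical rationality of the zeta function of a curve, in the form given by Kapranov \cite{Kap}. Taking a second moment over a family of translates goes back to work of Mordell and Davenport on character sums (see \cite{Dav}).

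The paper has three further sections. In Section 2, we introduce measures and define the volume of a variety. In Section 3, we study quotients by finite groups and prove Theorem \ref{thm:main}. In Section 4, we construct measures, prove Theorems \ref{thm:dc} and \ref{thm:php}, and ask some questions.

\section{Preliminaries}

\subsection{Set-up}
Let $K$ be a field, infinite unless we say otherwise. We write $\bar K$ for its algebraic closure and $\gal(K)$ for its absolute Galois group. ``Definable'' means definable with parameters in the language of rings. Our hypotheses pass to reducts, so the implications from them also apply to fields with extra structure. We write $\#X$ for the cardinality of $X$, and $kX$ for the disjoint union of $k$ copies of $X$.

For a relation $R\subseteq K^n\times K^n$, we set
$$\outd_R(x):=\#\{y\mid (x,y)\in R\},\qquad \ind_R(y):=\#\{x\mid (x,y)\in R\}.$$
We say that $R$ has \emph{finite valency} if both functions are bounded by an integer. The following hypotheses will appear.
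\begin{enumerate}
\item[(PHP)] Every definable injection of a definable set into itself is onto.
\item[(NP)] There is no definable injection $(k+1)K^n\to kK^n$ with $n,k\geqslant 1$.
\item[(DC)] There are no $n,k$ and definable $R\subseteq K^n\times K^n$ of finite valency such that $\ind_R\leqslant k<\outd_R$ everywhere on $K^n$.
\item[(M)] A non-trivial measure $\mu$ on $K$ is given (see Definition \ref{def:measure}).
\end{enumerate}
A label at the head of a statement indicates that the corresponding hypothesis is in force.

\subsection{Notion of measure and auxiliary facts}

\begin{definition}\label{def:measure}
A \emph{measure on $K$} is a sequence $\mu=(\mu_d)_{d\geqslant 0}$, where $\mu_d$ is a finitely additive probability measure on the definable subsets of $K^d$, such that:
\begin{enumerate}
\item $\mu_d(X)=\mu_d(Y)$ whenever there is a definable bijection between $X,Y\subseteq K^d$;
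\item $\mu_{d+e}(X\times Y)=\mu_d(X)\mu_e(Y)$ for definable $X\subseteq K^d$ and $Y\subseteq K^e$.
\end{enumerate}
It is \emph{non-trivial} if $0<\mu_e(A)<1$ for some $e$ and some definable $A\subseteq K^e$.
\end{definition}

\begin{example}
On an infinite ultraproduct of finite fields, the limit of the normalized counting measures is a non-trivial measure. On an algebraically closed field, giving mass $1$ to the Zariski dense sets defines a trivial measure.
\end{example}

\begin{remark}\label{rem:perfect}
A field with a measure is perfect. Indeed, if $K$ has characteristic $p$ and $t\notin K^p$, then $K^p$ and $t+K^p$ are disjoint subsets of $K$, both of measure $1$.
\end{remark}

We need to measure the set of points of a variety, which may admit no injection into an affine space of the same dimension. So we extend $\mu$ in two steps.

A definable set $X$ is \emph{$d$-rectifiable} if it has a finite partition into definable sets which are in definable bijection with sets $X_i\subseteq K^d$. We then put $\mu_d(X):=\sum_i\mu_d(X_i)$. A common refinement of two partitions shows that this is well defined. The extension is additive, multiplicative and invariant under definable bijections. We drop the index $d$ when it is clear.

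The next lemma is the only place where non-triviality is used. It says that, after adding random parameters, the points of a finite fibre can almost always be told apart.

\begin{lemma}\label{lem:sep}
(M) Let $f:Y\to X$ be a definable map whose fibres have at most $k$ elements, and let $\varepsilon>0$. There are $m$ and a definable $Y^{\circ}\subseteq Y\times K^m$ such that:
\begin{enumerate}
\item $Y^\circ$ has a finite partition into definable sets on which $f\times\mathrm{id}$ is injective;
\item for each $d$-rectifiable $Z$ and each definable $h:Z\to Y$, we have
$$\mu_{d+m}\big(\{(z,u)\in Z\times K^m\mid (h(z),u)\notin Y^\circ\}\big)\leqslant\varepsilon\,\mu_d(Z).$$
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Y\subseteq K^n$. Fix $A\subseteq K^e$ with $0<\mu(A)<1$, put $\alpha:=\max(\mu(A),1-\mu(A))$, and choose $r$ with $k\alpha^r\leqslant\varepsilon$. We identify with $K^m$ the space of tuples $u=(u_1,\dots,u_r)$ of polynomial maps $K^n\to K^e$ of degree less than $k$. The \emph{$u$-pattern} of $y\in Y$ is the set $\{i\mid u_i(y)\in A\}$. Let $Y^\circ$ consist of the pairs $(y,u)$ such that no other point of the fibre of $f$ through $y$ has the same $u$-pattern as $y$. Partitioning by the pattern gives Item (1).

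For $y\in Y$, consider the polynomials of degree less than $k$ which take the value $1$ at $y$ and vanish on the rest of its fibre. They form a non-empty affine space. We choose an element $q_y$ of it definably in $y$, by setting each coefficient in turn to $0$ unless the previous choices determine it.

Given $(z,u)$, put $y:=h(z)$ and $v_i:=u_i(y)$. Let $w_i$ be the tuple of non-constant coefficients of $u_i-q_yv_i$. This polynomial map vanishes at $y$, so it is determined by $y$ and $w_i$. Hence $(z,u)\mapsto(z,w,v)$ is a definable bijection
$$Z\times K^m\longrightarrow Z\times K^{m-er}\times(K^e)^r.$$
The pattern of $y$ depends only on $v$, and the patterns of the other points of its fibre depend only on $(z,w)$.

For $I\subseteq\{1,\dots,r\}$, let $A_I$ be the set of $v$ which give $y$ the pattern $I$. Let $B_I$ be the set of $(z,w)$ for which some other point of the fibre has the pattern $I$. The set in Item (2) corresponds to $\bigcup_IB_I\times A_I$. We have $\mu(A_I)\leqslant\alpha^r$, and each $(z,w)$ lies in at most $k$ of the sets $B_I$. So this union has measure at most $k\alpha^r\mu(Z)$.
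\end{proof}

A definable set $X$ is \emph{$d$-small} if there is a definable map $X\to K^d$ whose fibres have bounded finite size. For such $X$, we define
$$\nu_d(X):=\sup\{\mu_{d+m}(Z)\mid m\geqslant 0,\ Z\subseteq X\times K^m\text{ is $(d+m)$-rectifiable}\}.$$
It is immediate that $\nu_d$ is additive, is invariant under definable bijections, and agrees with $\mu_d$ on $d$-rectifiable sets.

\begin{prop}\label{prop:ext}
(M) Let $X$ be $d$-small and let $Y$ be $e$-small.
\begin{enumerate}
\item $\nu_d(X)$ is finite.
\item $\nu_{d+e}(X\times Y)=\nu_d(X)\nu_e(Y)$.
\item If $Y^\circ\subseteq Y\times K^m$ is given by Lemma \ref{lem:sep} for some map on $Y$ and some $\varepsilon\in(0,1)$, then $\nu_{e+m}(Y^\circ)\geqslant(1-\varepsilon)\nu_e(Y)$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Let $\pi:X\to K^d$ have fibres of size at most $k$, and let $Z\subseteq X\times K^l$ be rectifiable. Apply Lemma \ref{lem:sep} to $\pi\times\mathrm{id}:Z\to K^{d+l}$. The pieces of $Z^\circ$ are mapped injectively to $K^{d+l+m}$, and their images cover each point at most $k$ times. Hence $(1-\varepsilon)\mu(Z)\leqslant\mu(Z^\circ)\leqslant k$.

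(2) Products of rectifiable sets give the inequality ``$\geqslant$''. For the other one, apply Lemma \ref{lem:sep} to maps $X\to K^d$ and $Y\to K^e$ witnessing smallness. The resulting sets $X^\circ\subseteq X\times K^m$ and $Y^\circ\subseteq Y\times K^{m'}$ are rectifiable. Let $Z\subseteq X\times Y\times K^l$ be rectifiable. The set
$$\{((x,y,s),u,u')\in Z\times K^m\times K^{m'}\mid (x,u)\in X^\circ,\ (y,u')\in Y^\circ\}$$
has measure at least $(1-2\varepsilon)\mu(Z)$, and it embeds into $X^\circ\times Y^\circ\times K^l$. Therefore
$$(1-2\varepsilon)\mu(Z)\leqslant\mu(X^\circ)\mu(Y^\circ)\leqslant\nu_d(X)\nu_e(Y).$$

(3) For a rectifiable $Z\subseteq Y\times K^l$, the set of $((y,s),u)\in Z\times K^m$ with $(y,u)\in Y^\circ$ is rectifiable and embeds into $Y^\circ\times K^l$. Its measure is at least $(1-\varepsilon)\mu(Z)$.
\end{proof}

By a \emph{variety}, we mean a reduced quasi-projective $K$-scheme of pure dimension, which need not be irreducible. A \emph{curve} is a variety of dimension one. If $V$ is a variety of dimension $d$, then a partition into affine pieces identifies $V(K)$ with a definable set. This set is $d$-small by Noether normalization.

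\begin{definition}
(M) The \emph{volume} of a variety $V$ of dimension $d$ is $|V|:=\nu_d(V(K))$.
\end{definition}

\begin{lemma}\label{lem:vol}
(M) Let $V$ and $W$ be varieties.
\begin{enumerate}
\item $|V\times W|=|V|\,|W|$, and $|V\sqcup W|=|V|+|W|$ if $\dim V=\dim W$.
\item If $V$ and $W$ have isomorphic dense open subsets, then $|V|=|W|$.
\item $|\Aa^d|=|\Pp^d|=1$. A vector bundle over $V$ of constant positive rank has volume $|V|$, and so does its projectivization.
\item If $\dim V=0$, then $|V|=\#V(K)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Items (1) and (4) follow from Proposition \ref{prop:ext} and the definitions. If $V'$ has dimension less than $d$, then $V'(K)\times K$ is $d$-small and contains arbitrarily many disjoint copies of $V'(K)$. Hence $\nu_d(V'(K))=0$, which gives Item (2). Item (3) follows, since a vector bundle is trivial over a dense open set.
\end{proof}

\section{Finite group actions}

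In this section, we prove Theorem \ref{thm:main}. We first show that the volumes of the quotients of a variety by finite groups behave as if each point had a decomposition group. Next, we show that these groups are cyclic, which provides a substitute for the Frobenius element. Finally, we apply this to symmetric powers of curves.

\subsection{Basic facts}
Let $G$ be a finite group. All $G$-sets are finite. The \emph{mark} of a $G$-set $\Omega$ is the function $\fix_\Omega(H):=\#\Omega^H$ on the subgroups of $G$. For $g\in G$, we write $\fix_\Omega(g)$ for the number of fixed points of $g$. Let $\sur(o,j)$ be the number of surjections from an $o$-element set onto a $j$-element set.

\begin{fact}\label{fact:finite}
\begin{enumerate}
\item (Burnside) The marks of the transitive $G$-sets, taken up to isomorphism, form a basis of the space of rational-valued functions on the conjugacy classes of subgroups of $G$.
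\item A class function on $S_{n_1}\times\dots\times S_{n_r}$ is determined by its averages over the subgroups $U_1\times\dots\times U_r$, where $U_i\leqslant S_{n_i}$.
\item For $1\leqslant o\leqslant n$, we have
$$\sum_{j=1}^n\frac{(-1)^{j-1}}{j}\sur(o,j)=\begin{cases}1&\text{if }o=1,\\0&\text{if }o>1,\end{cases}
\qquad\sum_{j=1}^n\frac{(-1)^{j-1}}{j}\binom{n-1}{j-1}=\frac1n.$$
\end{enumerate}
\end{fact}

\begin{proof}
Item (1) holds because the table of marks is triangular with non-zero diagonal. Item (2) follows from Frobenius reciprocity, since the permutation characters of a symmetric group span its class functions. For Item (3), substitute $s=e^T-1$ and $s=T/(1-T)$ into the series $\log(1+s)$.
\end{proof}

\begin{definition}
A \emph{$G$-variety} is a variety $Y$ with an action of $G$ by $K$-automorphisms which is free on the $\bar K$-points of an invariant dense open subset. For a $G$-set $\Omega$, we put $Y_\Omega:=(Y\times\Omega)/G$.
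\end{definition}

Thus $Y_{G/U}=Y/U$. By Lemma \ref{lem:vol}(2), we may pass to the free locus when we compute volumes. Suppose that the action is free, that $F$ is a field containing $K$, and that $x\in(Y/G)(F)$. The fibre of $Y$ over $x$ is a $G$-torsor, so it is given by a homomorphism $\gal(F)\to G$. If $H$ is the image of this homomorphism, then for every $\Omega$:
\begin{equation}\label{eq:fibre}
\text{the fibre of $Y_\Omega\to Y/G$ over $x$ has exactly $\fix_\Omega(H)$ points over $F$.}
\end{equation}

\begin{lemma}\label{lem:mono}
(M) Let $Y$ be a $G$-variety and let $\Omega_1,\Omega_2$ be $G$-sets such that $\fix_{\Omega_1}(H)\leqslant\fix_{\Omega_2}(H)$ for all $H\leqslant G$. Then $|Y_{\Omega_1}|\leqslant|Y_{\Omega_2}|$.
\end{lemma}

\begin{proof}
We may assume that the action is free. Put $X:=(Y/G)(K)$ and $X_i:=Y_{\Omega_i}(K)$. Let $X_1^\circ\subseteq X_1\times K^m$ be given by Lemma \ref{lem:sep} for the projection $X_1\to X$ and some $\varepsilon\in(0,1)$.

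Take a point $(x,u)$ of $X\times K^m$ in an elementary extension of $K$, and let $F$ be the field $\dcl(K,x,u)$. By Lemma \ref{lem:sep}(1), all the points of $X_1^\circ$ above $(x,u)$ have coordinates in $F$. By \eqref{eq:fibre} and the assumption, $X_2$ has at least as many points above $x$ with coordinates in $F$. So there is an injection, definable over $K,x,u$, from the fibre of $X_1^\circ$ over $(x,u)$ into the fibre of $X_2$ over $x$.

By compactness, finitely many formulas define such injections for all $(x,u)$. Patching them, we get a definable injection $X_1^\circ\to X_2\times K^m$. Proposition \ref{prop:ext}(3) now gives $(1-\varepsilon)|Y_{\Omega_1}|\leqslant|Y_{\Omega_2}|$.
\end{proof}

\begin{cor}\label{cor:weights}
(M) For each $G$-variety $Y$, there are unique real numbers $m_H$, indexed by the conjugacy classes of subgroups of $G$, such that
$$|Y_\Omega|=\sum_{[H]}m_H\fix_\Omega(H)\qquad\text{for all $G$-sets $\Omega$}.$$
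These numbers, which we call the \emph{weights} of $Y$, are non-negative.
\end{cor}

\begin{proof}
Existence and uniqueness follow from Fact \ref{fact:finite}(1) and additivity. By the same fact, there are $N\geqslant 1$ and $G$-sets $\Omega_1,\Omega_2$ such that $\fix_{\Omega_2}-\fix_{\Omega_1}$ is $N$ times the indicator function of $[H]$. Then $Nm_H=|Y_{\Omega_2}|-|Y_{\Omega_1}|\geqslant 0$ by Lemma \ref{lem:mono}.
\end{proof}

\subsection{Volumes of quotients}

\begin{prop}\label{prop:cyclic}
(M) Let $Y$ be a $G$-variety. If $m_H>0$, then $H$ is cyclic.
\end{prop}

\begin{proof}
We first regard $Y$ as an $H$-variety. For an $H$-set $\Omega$, we have $(Y\times\Omega)/H=Y_{G\times_H\Omega}$, and
$$\fix_{G\times_H\Omega}(H')=\sum_{gH\in(G/H)^{H'}}\fix_\Omega(g^{-1}H'g).$$
By uniqueness, the weight of $H$ for this $H$-variety is $[N_G(H):H]\,m_H$. Hence we may assume that $H=G$.

Fix $n\geqslant 1$. We will show that $G$ has at most one subgroup of index $n$. This is enough, because a finite group with at most one subgroup of each order is cyclic.

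Consider the $(G\times S_n)$-variety $Y\times\Aa^n$, with weights $m'_{H'}$. For a function $\varphi$ on the conjugacy classes of subgroups of $G\times S_n$, write $\langle\varphi\rangle:=\sum_{[H']}m'_{H'}\varphi(H')$. Let $e$ be the indicator function of the subgroups which project onto $G$. Let $t$ be the indicator function of the subgroups which act transitively on $\{1,\dots,n\}$.

Call a $(G\times S_n)$-set $\Theta$ \emph{neutral} if $|(Y\times\Aa^n)_{\Omega\times\Theta}|=|Y_\Omega|$ for every $G$-set $\Omega$, where $S_n$ acts trivially on $\Omega$. Write the indicator function of $[G]$ as $\sum_sr_s\fix_{\Omega_s}$ for some $G$-sets $\Omega_s$ and rational numbers $r_s$. For a neutral $\Theta$, we get
\begin{equation}\label{eq:neutral}
\langle e\cdot\fix_\Theta\rangle=\sum_sr_s\,|(Y\times\Aa^n)_{\Omega_s\times\Theta}|=\sum_sr_s\,|Y_{\Omega_s}|=m_G.
\end{equation}
We use two kinds of neutral sets.

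First, let $n=n_1+\dots+n_j$ with all $n_i\geqslant 1$, and let $S:=S_{n_1}\times\dots\times S_{n_j}$. The set $S_n/S$ with the trivial action of $G$ is neutral, since the corresponding quotient is $Y_\Omega\times\Aa^n/S\cong Y_\Omega\times\Aa^n$. The set of surjections $\{1,\dots,n\}\to\{1,\dots,j\}$ is a disjoint union of $\binom{n-1}{j-1}$ sets of this kind. Its mark at a subgroup with $o$ orbits on $\{1,\dots,n\}$ is $\sur(o,j)$. By \eqref{eq:neutral} and Fact \ref{fact:finite}(3), we obtain
\begin{equation}\label{eq:trans}
\langle e\cdot t\rangle=m_G/n.
\end{equation}

Second, for $U\leqslant G$ of index $n$, let $I_U$ be the set of bijections $G/U\to\{1,\dots,n\}$. It is a transitive $(G\times S_n)$-set. The stabilizer of a point is the graph of a homomorphism $G\to S_n$ with transitive image. Therefore
$$(Y\times\Aa^n)_{\Omega\times I_U}\cong(Y\times\Omega\times\Aa^n)/G,$$
where $G$ permutes the coordinates of $\Aa^n$. By Galois descent, over the free locus this is a vector bundle on $Y_\Omega$. So $I_U$ is neutral.

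Suppose that $e(H')=1$ and that $H'$ fixes a point of some $I_U$. Then $H'$ is the graph of a transitive action of $G$ on $\{1,\dots,n\}$, so $t(H')=1$. The fixed points of $H'$ in $\bigsqcup_UI_U$ are the $G$-isomorphisms $G/U\to\{1,\dots,n\}$, where $U$ varies. There are exactly $n$ of them, one for each choice of the image of the trivial coset. Hence
$$e\cdot\sum_{[G:U]=n}\fix_{I_U}\ \leqslant\ n\cdot e\cdot t.$$
The weights are non-negative, so \eqref{eq:neutral} and \eqref{eq:trans} give $\#\{U\mid[G:U]=n\}\cdot m_G\leqslant m_G$. Since $m_G>0$, we are done.
\end{proof}

\begin{cor}\label{cor:density}
(M) For each $G$-variety $Y$, there is a class function $p:G\to\Rr_{\geqslant 0}$ such that
$$|Y/U|=\frac1{\#U}\sum_{g\in U}p(g)\qquad\text{for all }U\leqslant G.$$
\end{cor}

\begin{proof}
For each class $[H]$ of cyclic subgroups, spread the mass $\#G\cdot m_H$ evenly over the elements $g$ with $\langle g\rangle\in[H]$. This defines $p$. By Proposition \ref{prop:cyclic}, we have $|Y_\Omega|=\frac1{\#G}\sum_gp(g)\fix_\Omega(g)$. For $\Omega=G/U$, the claim follows by Frobenius reciprocity.
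\end{proof}

We call such a function $p$ a \emph{density} of $Y$. If $G$ is a symmetric group, then the density is unique by Fact \ref{fact:finite}(2).

\subsection{Symmetric powers of curves}

\begin{definition}
(M) For a curve $D$ and $n\geqslant 1$, let $a_n(D)$ be the value at an $n$-cycle of the density of the $S_n$-variety $D^n$.
\end{definition}

Note that $a_1(D)=|D|$. We write $\sym^ND:=D^N/S_N$.

\begin{lemma}\label{lem:zeta}
(M) Let $D$ be a curve.
\begin{enumerate}
\item In $\Rr[[T]]$, we have
$$\sum_{N\geqslant 0}|\sym^ND|\,T^N=\exp\Big(\sum_{n\geqslant 1}a_n(D)\frac{T^n}{n}\Big).$$
In particular, $a_n(\Pp^1)=1$ for all $n$.
\item If $D$ is smooth, projective and absolutely irreducible of genus $g$, and $D(K)\neq\emptyset$, then
$$\exp\Big(\sum_{n\geqslant 1}\big(a_n(D)-1\big)\frac{T^n}{n}\Big)$$
is a polynomial of degree at most $2g$.
\end{enumerate}
\end{lemma}

\begin{proof}
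(1) Let $p_N$ be the density of $D^N$, and let $N=n_1+\dots+n_r$. For $U_i\leqslant S_{n_i}$, we have $|D^N/\prod_iU_i|=\prod_i|D^{n_i}/U_i|$. By Fact \ref{fact:finite}(2), the restriction of $p_N$ to $\prod_iS_{n_i}$ is the product of the functions $p_{n_i}$. So $p_N$ takes the value $\prod_ia_{n_i}(D)$ on permutations with cycle lengths $n_1,\dots,n_r$. Since $|\sym^ND|$ is the average of $p_N$, the identity is the cycle index formula for symmetric groups. The last claim follows from $\sym^N\Pp^1\cong\Pp^N$.

(2) Let $J$ be the Jacobian of $D$, and let $N\geqslant 2g$. Since $D$ has a rational point, the Riemann--Roch theorem shows that $\sym^ND$ is the projectivization of a vector bundle over $J$ (see \cite{Sch} and \cite{Kap}). Hence $|\sym^ND|=|J|$. It remains to multiply the identity in Item (1) by $1-T$.
\end{proof}

Over a finite field, the next lemma would describe the Frobenius element at a random point of $\Pp^1(\Ff_{q^n})$.

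\begin{lemma}\label{lem:frob}
(M) Let $\Gamma$ be a finite group and let $Y$ be a $\Gamma$-variety with $Y/\Gamma\cong\Pp^1$. For each $n\geqslant 1$, there is a probability distribution on $\Gamma$, with expectation $\Ee_n$, such that
$$a_n(Y/U)=\Ee_n\big(\fix_{\Gamma/U}\big)\qquad\text{for all }U\leqslant\Gamma.$$
\end{lemma}

\begin{proof}
Let $p$ be a density of the $(\Gamma^n\rtimes S_n)$-variety $Y^n$, and let $c$ be the cycle $(1\,2\,\dots\,n)$. Then $q(\gamma):=p((\gamma,1,\dots,1)c)$ is a non-negative class function on $\Gamma$.

Fix $U\leqslant\Gamma$. For $S\leqslant S_n$, we have $(Y/U)^n/S=Y^n/(U^n\rtimes S)$. So the class function
$$S_n\ni s\longmapsto\frac{1}{(\#U)^n}\sum_{u\in U^n}p(us)$$
is the density of $(Y/U)^n$. Each element $uc$ is conjugate to $(\gamma,1,\dots,1)c$, where $\gamma$ is the product of the coordinates of $u$ along the cycle. When $u$ is uniformly distributed in $U^n$, this product is uniformly distributed in $U$. Hence
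$$a_n(Y/U)=\frac1{\#U}\sum_{\gamma\in U}q(\gamma)=\sum_{\gamma\in\Gamma}\frac{q(\gamma)}{\#\Gamma}\fix_{\Gamma/U}(\gamma).$$
Taking $U=\Gamma$ and using $a_n(\Pp^1)=1$, we see that $q/\#\Gamma$ has total mass $1$.
\end{proof}

\subsection{Existence of rational points}

\begin{prop}\label{prop:curves}
(M) Every absolutely irreducible curve over $K$ has volume $1$.
\end{prop}

\begin{proof}
Let $C$ be such a curve. Since $K$ is perfect and the volume is a birational invariant, we may assume that $C$ is smooth and projective. Choose $x\in K(C)$ such that $K(x)\subseteq K(C)$ is finite and separable, say of degree $\delta$, and let $M$ be the Galois closure of this extension. After a M\"obius transformation, the branch locus $B\subset\Pp^1(\bar K)$ of $M$ avoids $0$ and $\infty$. In particular, we can embed $M$ into $\bar K((x))$ over $K(x)$. We set
$$G:=\gal(M/K(x)),\qquad L:=M\cap\bar K,\qquad G_0:=\gal(M/L(x)),$$
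and $\Omega:=G/\gal(M/K(C))$. Since $C$ is absolutely irreducible, $G_0$ acts transitively on $\Omega$.

\smallskip
\noindent\textbf{Step 1.} \emph{The curves $D_{ij}$.}

Since $K$ is infinite, there are $\lambda_1,\lambda_2,\ldots\in K^\times$ such that the sets $\lambda_i^{-1}B$ are pairwise disjoint. Let $M_i$ be the image of $M$ under the substitution $x\mapsto\lambda_ix$ in $\bar K((x))$. We use this substitution to identify $\gal(M_i/K(x))$ with $G$. The branch locus of $M_i$ is $\lambda_i^{-1}B$.

The intersection of $M_i\bar K$ with a compositum of other fields $M_j\bar K$ is everywhere unramified over $\bar K(x)$, so it equals $\bar K(x)$. Hence the fields $M_i\bar K$ are linearly disjoint over $\bar K(x)$. It follows that, for a non-empty finite set $I$ of indices, the compositum $M_I$ of the fields $M_i$ with $i\in I$ has the Galois group
$$\Gamma_I:=\gal(M_I/K(x))=\{(g_i)_{i\in I}\in G^I\mid g_iG_0=g_jG_0\text{ for all }i,j\in I\}.$$

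For $i\neq j$, let $D_{ij}$ be the smooth projective curve whose function field is the field of invariants of the diagonal subgroup $G\leqslant\Gamma_{\{i,j\}}$. The group $\gal(K)$ acts on $\bar K((x))$ coefficientwise and commutes with the substitutions, so it acts on $M_iM_j$ through this diagonal. Therefore $K(D_{ij})\subseteq K((x))$. This shows that $D_{ij}$ is absolutely irreducible and has a rational point.

By Castelnuovo's inequality \cite[Theorem 3.11.3]{Sti}, the genus of $M_iM_j\bar K$ is bounded in terms of $\#G_0$ and the genus of $M\bar K$. So we can fix an integer $N$ which is greater than twice the genus of every $D_{ij}$. By Lemma \ref{lem:zeta}(2):
\begin{equation}\label{eq:vanish}
\text{the coefficient of $T^N$ in }\exp\Big(\sum_{n=1}^N\big(a_n(D_{ij})-1\big)\frac{T^n}n\Big)\text{ is zero.}
\end{equation}

\smallskip
\noindent\textbf{Step 2.} \emph{For all $n$, we have $0\leqslant a_n(D_{ij})\leqslant\#G_0$. Moreover, if $\#I=k$, then}
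\begin{equation}\label{eq:moment}
\frac1{k^2}\sum_{\substack{i,j\in I\\ i\neq j}}a_n(D_{ij})+\frac{\#G_0}{k}\ \geqslant\ 1+\frac{(a_n(C)-1)^2}{\delta}.
\end{equation}

We apply Lemma \ref{lem:frob} to the smooth projective curve with function field $M_I$. Letting $\Gamma_I$ act on $\Omega$ through its $i$-th coordinate, we get a quotient isomorphic to $C$. Letting $\Gamma_I$ act on $G_0$ by $\gamma\mapsto g_i\gamma g_j^{-1}$, where $i\neq j$, we get the quotient $D_{ij}$. Hence
$$a_n(C)=\Ee_n\big(\fix_\Omega(g_i)\big),\qquad a_n(D_{ij})=\Ee_n\big(\kappa(g_i,g_j)\big),$$
where $\kappa(g,h):=\#\{\gamma\in G_0\mid g=\gamma h\gamma^{-1}\}$. This gives the bounds on $a_n(D_{ij})$.

Fix $(g_i)_{i\in I}\in\Gamma_I$. All the $g_i$ lie in one coset of $G_0$. Let $O$ range over the orbits of $G_0$ acting on this coset by conjugation, and put
$$w_O:=\frac{\#O}{\#G_0},\qquad s_O:=\frac{\#\{i\in I\mid g_i\in O\}}{k}.$$
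Both families sum to $1$. We have $\kappa(g,h)=1/w_O$ if $g$ and $h$ lie in the same orbit $O$, and $\kappa(g,h)=0$ otherwise. Therefore
$$\frac1{k^2}\sum_{i,j\in I}\kappa(g_i,g_j)=\sum_O\frac{s_O^2}{w_O}=1+\sum_O\frac{(s_O-w_O)^2}{w_O}.$$
Let $f_O$ be the value of $\fix_\Omega$ on $O$. Since $G_0$ is transitive on $\Omega$, each point of $\Omega$ is fixed by exactly $\#G_0/\delta$ elements of the coset. Thus $\sum_Ow_Of_O=1$, and so $\sum_Ow_Of_O^2\leqslant\delta$. By the Cauchy--Schwarz inequality,
$$\Big(\frac1k\sum_{i\in I}\fix_\Omega(g_i)-1\Big)^2=\Big(\sum_O(s_O-w_O)f_O\Big)^2\leqslant\delta\sum_O\frac{(s_O-w_O)^2}{w_O}.$$
Combining the last two displays, we get
$$\frac1{k^2}\sum_{i,j\in I}\kappa(g_i,g_j)\geqslant 1+\frac1\delta\Big(\frac1k\sum_{i\in I}\fix_\Omega(g_i)-1\Big)^2.$$
We now take expectations. The terms with $i=j$ contribute at most $\#G_0/k$, and the expectation of a square is at least the square of the expectation. This proves \eqref{eq:moment}.

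\smallskip
\noindent\textbf{Step 3.} \emph{Passing to the limit.}

Let $\eta>0$. The vectors $(a_n(D_{ij}))_{n\leqslant N}$ lie in a fixed cube, and $D_{ij}=D_{ji}$. By Ramsey's theorem, there is an infinite set of indices on whose pairs each coordinate of these vectors varies by at most $\eta$. We apply \eqref{eq:moment} to arbitrarily large finite subsets of this set. For any $i\neq j$ in it, we obtain
$$a_n(D_{ij})\geqslant 1+\frac{(a_n(C)-1)^2}{\delta}-\eta\qquad(n\leqslant N).$$
Letting $\eta$ tend to $0$, we find a point $(b_n)_{n\leqslant N}$ in the closure of the set of vectors $(a_n(D_{ij})-1)_{n\leqslant N}$ such that
$$b_n\geqslant(a_n(C)-1)^2/\delta\geqslant 0\qquad(n\leqslant N).$$
By \eqref{eq:vanish} and continuity, the coefficient of $T^N$ in $\exp(\sum_{n\leqslant N}b_nT^n/n)$ is zero. As all $b_n$ are non-negative, this coefficient is at least $b_1^N/N!$. Hence $b_1=0$, and $|C|=a_1(C)=1$.
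\end{proof}

\begin{theorem}\label{thm:main}
An infinite field with a non-trivial measure is perfect and PAC, and its absolute Galois group is procyclic.
\end{theorem}

\begin{proof}
Such a field $K$ is perfect by Remark \ref{rem:perfect}. By Proposition \ref{prop:curves}, each absolutely irreducible affine plane curve over $K$ has volume $1$, so it has infinitely many rational points. This implies that $K$ is PAC (see \cite[Theorem 11.2.3]{FrJa}).

Let $K\subseteq L$ be a finite Galois extension with group $G$, and consider the $G$-variety $Y:=\mathrm{Spec}(L)$. By Lemma \ref{lem:vol}(4) and \eqref{eq:fibre}, we have $|Y_\Omega|=\fix_\Omega(G)$ for all $\Omega$. So $m_G=1$, and $G$ is cyclic by Proposition \ref{prop:cyclic}.
\end{proof}

\begin{remark}
Weil's theorem was not used above. For the counting measure, the argument therefore also gives a proof, independent of the Riemann hypothesis for curves, that infinite ultraproducts of finite fields are PAC.
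\end{remark}

\section{The PAC property in particular classes of fields}

We now apply Theorem \ref{thm:main}. In each case, we first produce a measure and then check that it is non-trivial.

\subsection{General methods}
We call a measure $\mu$ \emph{balanced} if
$$\int\outd_R\,d\mu_n=\int\ind_R\,d\mu_n$$
for each $n$ and each definable relation $R$ of finite valency on $K^n$.

The next result combines two known arguments. The first is Tarski's alternative between invariant measures and paradoxical decompositions (see \cite{Wag}). The second is the multiplicativity of pure states (see \cite{BSS}).

\begin{prop}\label{prop:exist}
If $K$ satisfies (NP), then it has a measure. If $K$ satisfies (DC), then it has a balanced measure.
\end{prop}

\begin{proof}
In the first case, let $\mathcal R_n$ be the set of graphs of definable bijections between subsets of $K^n$. In the second case, let $\mathcal R_n$ be the larger set of all definable relations of finite valency on $K^n$. Let $\mathcal F_n$ be the real vector space spanned by the indicator functions of the definable subsets of $K^n$. Let $W_n$ be the subspace spanned by the functions $\outd_R-\ind_R$ for $R\in\mathcal R_n$.

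\smallskip
\noindent\textbf{Claim.} No element of $W_n$ is strictly positive everywhere.

\begin{proof}[Proof of Claim]
Suppose that there is one. It takes finitely many values, so we can make its coefficients rational and clear denominators. Replacing relations by their inverses where necessary, we find $R_1,\dots,R_r\in\mathcal R_n$ such that $\sum_i(\outd_{R_i}-\ind_{R_i})\geqslant 1$.

In the first case, $R_i$ is the graph of a bijection $X_i\to Y_i$, and the inequality reads
$$1+\sum_{i=1}^r\big(1_{Y_i}+1_{K^n\setminus X_i}\big)\leqslant r.$$
So the disjoint union of $K^n$ and all the sets $Y_i$ and $K^n\setminus X_i$ embeds definably into $rK^n$. Each $Y_i\sqcup(K^n\setminus X_i)$ is in definable bijection with $K^n$, which contradicts (NP).

In the second case, we add identity relations on suitable definable sets, so that $\sum_i\ind_{R_i}$ becomes a constant $k$. Then $\sum_i\outd_{R_i}>k$ everywhere. For pairwise distinct $c_i\in K$, the relation
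$$\bigcup_i\{((x,s),(y,s+c_i))\mid(x,y)\in R_i,\ s\in K\}$$
on $K^{n+1}$ contradicts (DC).
\end{proof}

By the Claim, the sublinear functional $f\mapsto\max f$ is non-negative on $W_n$. The Hahn--Banach theorem gives a linear functional on $\mathcal F_n$ which is bounded above by it and vanishes on $W_n$. This is a finitely additive probability measure on $K^n$. For $d\leqslant n$, its marginal on $K^d$ vanishes on $W_d$.

Let $\mathcal M$ be the set of sequences $(\mu_d)_d$ of finitely additive probability measures such that $\mu_d$ vanishes on $W_d$ and $\mu_{d+1}(X\times K)=\mu_d(X)$ for all $d$ and $X$. It is convex, and compact in the topology of pointwise convergence. It is non-empty by compactness and the previous paragraph. By the Krein--Milman theorem, it has an extreme point $\mu$. Condition (1) of Definition \ref{def:measure} holds for all elements of $\mathcal M$, so it remains to check Condition (2).

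Let $A\subseteq K^e$ be definable. If $0<\mu(A)<1$, then $\mu^A(X):=\mu(A\times X)/\mu(A)$ defines an element of $\mathcal M$, and so does the analogous formula for $K^e\setminus A$. We have
$$\mu=\mu(A)\,\mu^A+(1-\mu(A))\,\mu^{K^e\setminus A}.$$
Since $\mu$ is extreme, $\mu^A=\mu$, that is, $\mu(A\times X)=\mu(A)\m\!\!\;\mu(X)$ for all $X$. If $\mu(A)\in\{0,1\}$, then this equality is clear.
\end{proof}

\subsection{Measurable fields}

\begin{theorem}\label{thm:dc}
A field satisfies double counting, that is (DC), if and only if it is finite or pseudofinite.
\end{theorem}

\begin{proof}
The condition (DC) is a scheme of first-order sentences true in all finite fields, which gives one implication.

Let $K$ be an infinite field satisfying (DC), and let $\mu$ be a balanced measure on $K$. Points have measure $0$, and with at most one exception the non-empty fibres of $x\mapsto x^2+x$ have two elements. So the image of this map has measure $1/2$, and $\mu$ is non-trivial. By Theorem \ref{thm:main}, $K$ is perfect and PAC, and $\gal(K)$ is procyclic. In view of Ax's theorem, it remains to find an extension of each degree $n$. We argue as in \cite{KS}.

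Identify $K^n$ with the set of monic polynomials of degree $n$. For $n=n_1+\dots+n_j$ with all $n_i\geqslant 1$, multiplication of monic polynomials of degrees $n_1,\dots,n_j$ is a map $K^n\to K^n$ with bounded fibres. Since $\mu$ is balanced, the average size of its fibres is $1$. So the average number of ordered factorizations into $j$ non-constant monic factors is $\binom{n-1}{j-1}$. For a separable polynomial with $o$ irreducible factors, this number is $\sur(o,j)$. The separable polynomials have measure $1$ by Lemma \ref{lem:vol}(2). By Fact \ref{fact:finite}(3), the irreducible polynomials have measure $1/n>0$.
\end{proof}

We recall two notions. A structure is \emph{measurable} (\cite{MS}) if each non-empty definable set is assigned a dimension in $\mathbb N$ and a positive real measure, subject to a definability condition and the following rules.
\begin{itemize}
\item A finite set has dimension $0$, and its measure is its cardinality.
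\item The dimension of a finite disjoint union is the largest dimension of a part. Its measure is the sum of the measures of the parts of that dimension.
\item If all fibres of a definable surjection $X\to Y$ have the same dimension and measure, then those of $X$ are obtained from those of $Y$ and of the fibre by adding dimensions and multiplying measures.
\end{itemize}
A \emph{strong ordered Euler characteristic} (\cite{KS}) assigns to each definable set $X$ an element $\chi(X)\geqslant 0$ of a partially ordered commutative ring with $0<1$. It is additive, takes the value $1$ on points, and satisfies $\chi(X)=c\,\chi(Y)$ whenever all fibres of a definable map $X\to Y$ have the value $c$.

\begin{cor}\label{cor:ms}
\begin{enumerate}
\item Every infinite field definable in a measurable structure is pseudofinite.
\item A field has a strong ordered Euler characteristic if and only if it is finite or pseudofinite.
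\end{enumerate}
\end{cor}

\begin{proof}
We check (DC) in both cases. Suppose that $R$ has finite valency on $K^n$ and that $\ind_R\leqslant k<\outd_R$. For each of the two projections $R\to K^n$, we partition $K^n$ according to the size of the fibre.

In the measurable case, the first projection shows that $R$ and $K^n$ have the same dimension, and that the measure of $R$ is at least $k+1$ times that of $K^n$. The second projection shows that it is at most $k$ times that of $K^n$, a contradiction.

For an Euler characteristic, we get $(k+1)\chi(K^n)\leqslant\chi(R)\leqslant k\chi(K^n)$ in the same way. This contradicts $\chi(K^n)\geqslant 1$.

Theorem \ref{thm:dc} now gives Item (1) and one implication in Item (2). Conversely, a finite or pseudofinite field embeds elementarily into an ultraproduct of finite fields, and non-standard cardinality is a strong ordered Euler characteristic.
\end{proof}

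\subsection{Bounded and supersimple fields}

\begin{theorem}\label{thm:php}
For an infinite bounded field $K$, the following are equivalent.
\begin{enumerate}
\item $K$ satisfies (PHP).
\item $K$ satisfies (NP).
\item $K$ is perfect and PAC, and $\gal(K)$ is procyclic.
\item $K$ is elementarily equivalent to an ultraproduct of algebraic extensions of finite fields.
\end{enumerate}
\end{theorem}

\begin{proof}
$(1)\Rightarrow(2)$ The set $kK^n$ is a proper subset of $(k+1)K^n$.

$(2)\Rightarrow(3)$ By Proposition \ref{prop:exist}, $K$ has a measure $\mu$, so it is perfect. We may assume that $K$ is not algebraically closed. Then some finite extension $L$ of $K$ has a cyclic extension of prime degree $\ell$. If $\ell$ is not the characteristic, we may assume that $L$ contains the $\ell$-th roots of unity, and we put $A:=(L^\times)^\ell\leqslant L^\times$. Otherwise, we put $A:=\{y^\ell-y\mid y\in L\}\leqslant(L,+)$.

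By Kummer theory or Artin--Schreier theory, $A$ is a proper subgroup. It has finite index $r$, because $L$ is bounded. A basis identifies $L$ with $K^e$. The cosets of $A$ are in definable bijection with each other and cover $K^e$ up to at most one point. Hence $\mu(A)=1/r$, and Theorem \ref{thm:main} applies.

The two remaining implications are standard, and we include them for completeness.

$(3)\Rightarrow(4)$ The absolute Galois group of a PAC field is projective (\cite[Theorem 11.6.2]{FrJa}). Hence $\gal(K)\cong\Zz_S:=\prod_{\ell\in S}\Zz_\ell$ for some set $S$ of primes. Let $K_0$ be the \emph{algebraic part} of $K$, that is, the relative algebraic closure of the prime field. Its absolute Galois group is a quotient of $\Zz_S$, so it is procyclic. By \cite{Ax} (see also \cite[Section 20.10]{FrJa}), there is an infinite ultraproduct $P$ of finite fields $F_i$ whose algebraic part is $K_0$.

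Let $K_i$ be the union of the finite extensions of $F_i$ whose degree is divisible by no prime from $S$, and let $K'\supseteq P$ be the ultraproduct of the fields $K_i$. Then $K'$ is perfect, it is PAC by Weil's bound, and $\gal(K')\cong\Zz_S$. Consider a polynomial over the prime field. The degrees of its irreducible factors over $P$ involve only primes from $S$, so these factors stay irreducible over $K'$. Hence the algebraic part of $K'$ is $K_0$ as well.

Any two epimorphisms $\Zz_S\to\gal(K_0)$ differ by an automorphism of $\Zz_S$. Thus $K$ and $K'$ are perfect PAC fields, regular over $K_0$, whose absolute Galois groups are isomorphic over $\gal(K_0)$. Such fields are elementarily equivalent by \cite[Theorem 20.3.3]{FrJa}.

$(4)\Rightarrow(1)$ Since (PHP) is a first-order scheme, it is enough to prove it for an algebraic extension $E$ of a finite field. Let $f$ be a definable injection of $X\subseteq E^n$ into itself, and let $x\in X$. Choose $\Ff_q\subseteq E$ containing the parameters and the coordinates of $x$. The map $f$ commutes with the automorphism $y\mapsto y^q$, so it permutes the finite set $X\cap\Ff_q^n$. Hence $x$ is in its image.
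\end{proof}

Supersimple fields are bounded by \cite{PiPo}, so we obtain the following.

\begin{cor}
An infinite supersimple field which satisfies (NP) in the language of rings is PAC.
\end{cor}

\subsection{Other examples and questions}
We return to the structures studied by Hoffmann and Kowalski.

\begin{example}\label{ex:gtcf}
Let $G$ be a finite group and let $L$ be an existentially closed field with an action of $G$. The field of invariants $L^G$ is perfect and PAC, and its absolute Galois group is the universal Frattini cover of $G$ (\cite{HK1}; see also \cite[Section 2]{BK}, where this is traced back to Sj\"ogren). This profinite group has the same minimal number of generators as $G$. So $L^G$ is bounded, and by Theorem \ref{thm:php} it satisfies (PHP) if and only if $G$ is cyclic.
\end{example}

\begin{example}
In \cite{HK2}, a substructure of a stable structure is called PAC if it finitely satisfies every stationary type over itself. Counting principles do not imply this property in an arbitrary stable theory. Consider a surjection $X\to Y$ between two infinite sorts, all of whose fibres have two elements. The substructure consisting of $Y$ and no point of $X$ is definably closed. It is a pure set, so it is pseudofinite. However, the generic type of $X$ over it is stationary and is not finitely satisfiable in it.
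\end{example}

Example \ref{ex:gtcf} shows that supersimple PAC fields may fail (NP). So an approach to the whole of Pillay's conjecture by counting would need a weaker form of invariance.

\begin{question}
Let $K$ be an infinite perfect bounded field. Suppose that the definable subsets of each $K^n$ carry a finitely additive probability measure which vanishes on proper subvarieties and is invariant under birational transformations. Is $K$ PAC?
\end{question}

In Theorem \ref{thm:php}, boundedness served only to exclude trivial measures. We do not know what happens without it.

\begin{question}
Is every infinite field satisfying (PHP) a PAC field?
\end{question}

\end{document}
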